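\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\plog}{\operatorname{polylog}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Ramanujan Graphs of All Degrees from Polylogarithmic Seeds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $d\ge3$ and every large $n$ there is a $d$-regular Ramanujan graph on $(1+o(1))n$ vertices that is specified by $\plog(n)$ bits, and in which the neighbors of any vertex can be computed from those bits in time $\plog(n)$. The graphs are simple and non-bipartite, and the bound $2\sqrt{d-1}$ holds with no error term. Such families were previously known only when $d-1$ is a prime power.

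A uniformly random seed works with probability bounded away from zero. So Ramanujan graphs of every degree can be sampled, with constant success probability, in polylogarithmic time.

The proof builds the graph in layers. Each layer needs only polylogarithmic independence, even at the edge of the spectrum.
\end{abstract}

\section{Introduction}

The first Ramanujan graphs came with a formula. From the name of a vertex one could compute its neighbors in time polynomial in the length of that name, so graphs far too large to store could still be used. These constructions only reach degrees that are one more than a prime power. Marcus, Spielman and Srivastava \cite{MSS1} proved that bipartite Ramanujan graphs exist in every degree, and asked for efficient versions of their method. Several efficient constructions are now known. All of them write down the whole graph, and none gives it a short formula. In this paper we show that short formulas exist in every degree, and that a random one has a constant chance of being correct.

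The difficulty is the lack of room. The second eigenvalue of a random regular graph fluctuates around $2\sqrt{d-1}$ on the scale $n^{-2/3}$, and only walks of length about $n^{1/3}$ can see this scale. The usual way to shorten a description is to make the random choices $k$-wise independent, and here that seems to require $k\approx n^{1/3}$.

We avoid this by adding the edges in layers, each of which uses a small fraction of the edges that are still missing. We record the effect of the existing edges in a matrix that we call the scattering matrix. One layer changes this matrix by a geometrically convergent series, so polylogarithmic independence suffices to imitate a truly random layer. We then show that three traces of the scattering matrix approximately obey a closed system of equations. With constant probability this system enters a regime in which the matrix decays, and the finished graph is then Ramanujan.

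\section{Technical Introduction and Preliminaries}

\subsection{Explicit Ramanujan Graphs}

Fix $d\ge3$, and put $q=d-1$ and $u=q^{-1/2}$. We call a $d$-regular graph \emph{Ramanujan} if its adjacency matrix has norm at most $2\sqrt q$ on the orthogonal complement of the all-ones vector $\one$. Such a graph is connected and non-bipartite, and its double cover is a bipartite Ramanujan graph.

A family of graphs is \emph{weakly explicit} if its $n$-vertex member can be written down in time $n^{O(1)}$. It is \emph{strongly explicit} if the neighbors of a given vertex can be found in time $\plog(n)$. Mohanty, O'Donnell and Paredes \cite{MOP} also consider \emph{probabilistically strongly explicit} families, in which the neighbor algorithm reads a short random seed. They obtain these with the eigenvalue bound $2\sqrt q+\epsilon$.

We remove the $\epsilon$ (Theorem~\ref{thm:main}). Our success probability is a positive constant, rather than $1-o(1)$. Fixing a good seed gives a family that is strongly explicit with $\plog(n)$ bits of advice. We can find such a seed deterministically in polylogarithmic space, but not in polylogarithmic time. So we do not obtain a family that is strongly explicit without advice or randomness.

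\subsection{Pseudorandom Permutations}

Let $k=\lceil\log^Cn\rceil$ for a sufficiently large constant $C$. A random permutation of a set of size $\ell\in[n^{1/3},n]$ is \emph{pseudorandom} if its values at any $k$ points are within total variation distance $2^{-k}$ of those of a uniform permutation. Such families were studied by Kaplan, Naor and Reingold \cite{KNR}.

We use the swap-or-not shuffle of Hoang, Morris and Rogaway \cite{HMR}. A round picks a random $c\in\mathbb Z_\ell$ and swaps each pair $\{x,c-x\}$ or not, according to a random bit. They prove that after $R$ rounds the images of $k$ points are within distance $\frac{2\ell^{3/2}}{R+2}(\frac{k+\ell}{2\ell})^{R/2+1}$ of uniform. These images depend on at most $k$ bits in each round, so $k$-wise independent bits suffice. Thus a pseudorandom permutation has a seed of $\plog(n)$ bits, and both it and its inverse can be evaluated in time $\plog(n)$.

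We will use the following consequence. Suppose a function of polylogarithmically many independent permutations is a sum of terms that each read at most $k$ values, and that the suprema of these terms sum to at most $2^{k/2}$. Then replacing uniform permutations by pseudorandom ones changes its expectation by at most $2^{-k/3}$.

\subsection{The Construction}\label{sec:construction}

Let $\alpha=(\log n)^{-40}$ and $N=2\lceil\log^{2000}n\rceil$. Let $m_1$ be a sufficiently large fixed power of $N$, and let $m=\lceil n/(Nm_1)\rceil$. We have not tried to optimize any exponent. An \emph{$m$-lift} of a graph replaces each vertex by a \emph{fibre} of $m$ vertices, and each edge by a perfect matching between two fibres.

\begin{enumerate}
\item Choose a uniformly random simple $d$-regular graph $B$ on $N$ vertices and a random vertex $v$. Let $H_0=B-v$.
\item Let $H_1$ be a uniformly random $m_1$-lift of $H_0$. Let $H$ be an $m$-lift of $H_1$ whose matchings are independent pseudorandom permutations. Call the vertices of degree $d-1$ \emph{stubs}. There are $\ell_0=dm_1m$ of them in $H$.
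\item While the number $\ell$ of unused stubs exceeds $n^{2/5}$, reorder them by a fresh pseudorandom permutation, and cut the last $d\lfloor\alpha\ell/d\rfloor$ of them into \emph{blocks} of size $d$. Each such round is a \emph{layer}.
\item Reorder the unused stubs once more, and cut all of them into blocks.
\end{enumerate}
For every block, add a new vertex adjacent to its $d$ stubs. The result is a simple $d$-regular graph $G$ on $Nm_1m$ vertices.

\subsection{Related Work}

Strongly explicit Ramanujan graphs for prime powers $q$ are due to Lubotzky, Phillips and Sarnak \cite{LPS}, Margulis \cite{Mar} and Morgenstern \cite{Mor}. See Kharlampovich, Pak and Vdovina \cite{KPV} for recent strongly explicit towers of $2$-lifts. For general degrees, Cohen \cite{Coh} constructed bipartite Ramanujan multigraphs in polynomial time. Jadbabaie, Saberi and Sra \cite{JSS} and Xu \cite{Xu} found the $2$-lifts of \cite{MSS1} efficiently. Huang, McKenzie and Yau \cite{HMY} proved that about $69\%$ of large $d$-regular graphs are Ramanujan. We apply their work to the small graph $B$.

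The closest work is the weakly explicit construction of non-bipartite Ramanujan graphs by OpenAI \cite{OAI}. It exposes edges one at a time, replaces the missing edges by trees, centers the stubs to remove the trivial eigenvalue, and gains at the edge of the spectrum through a bias. We borrow all four ideas. The choices made there depend on the whole graph, and that paper notes that it gives no local adjacency algorithm. Our construction makes no adaptive choices, and the bias appears only in the analysis.

Fixing a small fraction of the variables pseudorandomly at a time goes back to Ajtai and Wigderson \cite{AW}; see also Forbes and Kelley \cite{FK}. Our analysis of $H$ uses a theorem and the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}.

\subsection{Conventions}

All statements are for large $n$. We fix a small constant $c_0>0$ and put $Y=n^{c_0}$. A large constant $K$ is chosen in Section~\ref{sec:edge}. Constants in $O(\cdot)$ may depend on $d$ and $K$, while $C_d$ depends only on $d$. We write $O^*(f)$ for $O(Y^Cf)$ with $C$ an absolute constant. We take $c_0$ so small that every factor $O^*(1)$ below is at most $n^{1/300}$. As we always have $\ell\ge n^{1/3}$, such a factor is at most $\ell^{1/100}$.

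\section{Gluing and The Scattering Matrix}\label{sec:gluing}

Let $V_\ell$ be the space of vectors on $\ell$ stubs that sum to zero. We view operators on $V_\ell$ as $\ell\times\ell$ matrices with zero row and column sums.

Let $\cF$ be the space of functions on the vertices of $G$ that sum to zero and are constant on the new vertices. The compression $\bar A$ of the adjacency matrix to $\cF$ does not depend on the blocks. Let $\Xi:V_{\ell_0}\to\cF$ be extension by zero. For $\sigma=\pm1$ define
\[
M_\sigma=2\sqrt q-\sigma\bar A-u\,\Xi\Xi^T,\qquad
S_\sigma=(1-u^2)\,\Xi^TM_\sigma^{-1}\Xi-u .
\]
The term $u\,\Xi\Xi^T$ is the effect of hanging an infinite tree on each stub. We call $S_\sigma$ the \emph{scattering matrix}. If $M_\sigma\succ0$ then $S_\sigma\succeq-u$.

For a partition into blocks, let $Q$ be the block diagonal matrix with all-ones blocks, and let $W=u(Q-I)$ on $V_\ell$. Put $\varphi(W)=W(I+uW)^{-1}$. For $S\succeq-u$, we say that the partition is \emph{good for $S$} if all eigenvalues of $\varphi(W)(S+u)$, which are real, are less than $1$.

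\begin{lemma}\label{lem:criterion}
If $M_\pm\succ0$ and the partition is good for both $S_+$ and $S_-$, then $G$ is Ramanujan.
\end{lemma}
\begin{proof}
The space $\one^\perp$ is the sum of $\cF$ and the zero-sum functions on the new vertices. Eliminating the second summand by a Schur complement, we see that $2\sqrt q-\sigma A_G$ is positive definite on $\one^\perp$ if and only if
\[
M_\sigma-\Xi\left(\frac{Q}{2\sqrt q}-u\right)\Xi^T\succ0 .
\]
The operator $Q$ has eigenvalues $d$ and $0$. Checking both gives $Q/(2\sqrt q)-u=(1-u^2)\varphi(W)$. So the condition says that the partition is good for $S_\sigma$.
\end{proof}

Now suppose that only some blocks have been chosen. Let $\Pi$ be the projection onto the vectors of $V_\ell$ that vanish on these blocks. Let $W$ be zero on the range of $\Pi$, and equal to $u(Q-I)$ on its complement in $V_\ell$. That complement consists of vectors that are constant on the unused stubs, so it does not matter how the partition is completed. The result of \emph{gluing} the blocks is
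\begin{equation}\label{eq:glue}
S'=\Pi\,S(I-WS)^{-1}\,\Pi ,
\end{equation}
a matrix on the unused stubs. Gluing two families in turn is the same as gluing their union.

\begin{lemma}\label{lem:glue}
Let $S\succeq-u$, and suppose that $WS$ has spectral radius less than $1$. Then $S'\succeq-u$, and every partition of the unused stubs that is good for $S'$ completes the chosen blocks to a partition that is good for $S$. If no stubs are left, the chosen blocks are good for $S$.
\end{lemma}
\begin{proof}
Let $R=S+u$. For $0\le t\le1$ we have
\[
I-R\varphi(tW)=(I-tSW)(I+tuW)^{-1},
\]
which is invertible. By continuity, $I-R^{1/2}\varphi(W)R^{1/2}\succ0$. This proves the last claim, and shows that $R'=(I-R\varphi(W))^{-1}R\succeq0$. As $\Pi W=0$, the same identity gives $\Pi R'\Pi=S'+u\Pi$.

Let $W'$ belong to a partition of the unused stubs. Then $\varphi(W+W')=\varphi(W)+\varphi(W')$. So the whole partition is good if and only if the eigenvalues of $\varphi(W')R'$ are less than $1$. Its nonzero eigenvalues are those of $\varphi(W')\Pi R'\Pi$.
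\end{proof}

The purpose of Steps 1 and 2 is to make every entry of the scattering matrix small. We prove the following in Appendix~\ref{sec:start}.

\begin{theorem}\label{thm:start}
With probability at least $1/3$ there is a $\mu_0\in[0,\plog(n)]$ such that, for both signs, $M_\sigma\succ0$, every entry of $S=S_\sigma$ has absolute value at most $\alpha/8$, and each of
\[
\|S\|,\quad \sum_aS_{aa}^2,\quad |\tr S|,\quad |\tr S^2-\ell_0|,\quad |\tr S^3-\mu_0\ell_0|
\]
is at most $\plog(n)$.
\end{theorem}

\section{One Random Block}\label{sec:block}

In this section $S$ is a complex symmetric matrix on $V_\ell$. Write $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_3$ for the Schatten $3$-norm, and put
\[
p_j=\ell^{-j/2}\tr S^j,\quad \chi=\|S\|_F^2/\ell,\quad \lambda=\|S\|_3/\sqrt\ell,\quad D=\sum_a|S_{aa}|^2 .
\]
Then $\|S\|\le\lambda\sqrt\ell$, $\lambda^2\le\chi$, and $|p_j|\le\lambda^j$ for $j\ge3$. If $S$ is real and $S\succeq-u$, then $\chi=p_2$ and
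\begin{equation}\label{eq:lambda}
p_3\le\lambda^3\le p_3+2p_2\ell^{-1/2}.
\end{equation}

\begin{definition}
Let $1\le X\le Y$. We call $S$ \emph{$\Theta$-tame} at scale $X$ if, for all \emph{difference vectors} $y=e_a-e_b$ and $y'=e_{a'}-e_{b'}$,
\[
|y^TSy'|\le\Theta\alpha,\quad \|Sy\|^2\le\Theta X,\quad D\le\Theta Y^3,\quad \chi\le\Theta K,\quad |p_1|\le\Theta K .
\]
\end{definition}

By averaging, the entries of such a matrix are at most $\Theta\alpha$ and its rows have squared norm at most $\Theta X$.

Assume that $S$ is $8$-tame, and glue one uniformly random block $(i_1,\dots,i_d)$. Write $\Delta f$ for the resulting change in a quantity $f$, and set
\[
\cL f=\tfrac\ell d\,\E\,\Delta f,\qquad \cV f=\tfrac\ell d\,\E\,|\Delta f|^2 .
\]
We think of the step as taking time $d/\ell$.

Let $E$ be the matrix with columns $e_{i_1},\dots,e_{i_d}$, and write $[r]=E^Tr$ and $[A]=E^TAE$. With $J$ the $d\times d$ all-ones matrix, put
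\[
w_0=u(J-I),\qquad \Gamma=(I-J/\ell)^{-1},\qquad w=w_0\Gamma,\qquad T=(I-w[S])^{-1}w .
\]
If $\hat E$ is $E$ with its columns centered, then $W=\hat Ew\hat E^T$ and $I-\Pi=\hat E\Gamma\hat E^T$ on $V_\ell$. Hence
\begin{equation}\label{eq:wood}
S(I-WS)^{-1}=S+SETE^TS .
\end{equation}

Let $\zeta_a=\ell^{-1}+\max_{b\ne a,\,c}|S_{i_bi_c}|$ and $\zeta=\max_a\zeta_a$. Tameness gives $\zeta=O(\alpha)$ and $\E[\zeta_a^2\mid i_a]=O(Y^3/\ell)$. Since $w_0$ has zero diagonal and $T$ is symmetric,
\begin{equation}\label{eq:T}
(T-w_0)_{ab}=O(\min(\zeta_a,\zeta_b)),\qquad (T-w-w[S]w)_{ab}=O(\zeta_a\zeta_b).
\end{equation}

We compute expectations by the following \emph{averaging rule}. An average over $\nu$ distinct random indices is $\ell^{-\nu}(1+O(1/\ell))$ times a sum over distinct values. By inclusion--exclusion, that sum is a bounded combination of unrestricted sums in which some indices may be identified. As our vectors and matrices have zero sums, an unrestricted sum vanishes when some index occurs in it only once.

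\begin{lemma}\label{lem:mean}
For $r,r'\in V_\ell$ and $A\in\{S,S^*S\}$,
\begin{equation}\label{eq:mean}
\E\,[r]^Tw_0[A]w_0[r']=\frac d{\ell^2}\bigl(\tr A\cdot r^Tr'+r'^TAr\bigr)+O^*(\ell^{-2})\|r\|\|r'\| .
\end{equation}
The expectation of $[r]^TT[r']$ is given by the right side with $A=S$. In particular, it is $O(\ell^{-3/2})\|r\|\|r'\|$. For symmetric $A,A'$ on $V_\ell$,
\begin{multline}\label{eq:cov}
\E\,\tr(w_0[A])\tr(w_0[A'])=\frac{2d}{\ell^2}\tr AA'\\
+O\bigl(\ell^{-3}\|A\|_F\|A'\|_F+\ell^{-2}\|\mathrm{diag}A\|\,\|\mathrm{diag}A'\|\bigr).
\end{multline}
\end{lemma}
\begin{proof}
The left side of \eqref{eq:mean} is $u^2\sum_{a\ne b,\,c\ne e}\E\,r_{i_a}A_{i_bi_c}r'_{i_e}$. The patterns $a=e,b=c$ and $a=c,b=e$ each occur $d(d-1)=d/u^2$ times, and give the two main terms. The corrections to these, and the patterns with more indices, contribute
\[
O\bigl(\ell^{-2}\max_i|A_{ii}|+\ell^{-3}(|\tr A|+\|A\|)\bigr)\|r\|\|r'\| .
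\]
The proof of \eqref{eq:cov} is the same.

By symmetry $\E W$ is a scalar on $V_\ell$, and $\tr W=0$. So $\E\,[r]^Tw[r']=0$. Replacing $w[S]w$ by $w_0[S]w_0$ costs $O(\ell^{-2})\|r\|\|r'\|$. By Cauchy--Schwarz, the remainder in \eqref{eq:T} costs $O(Y^3\ell^{-2})\|r\|\|r'\|$.
\end{proof}

The next lemma is the source of the closed system of equations. Put
\[
\epsilon_1=\ell^{-1/2},\qquad \epsilon_2=\sqrt{p_2/\ell}+\ell^{-1},\qquad \epsilon_3=\lambda\ell^{-1/2}+\ell^{-1},\qquad \gamma=(q-1)/\sqrt q .
\]

\begin{lemma}\label{lem:traces}
Let $S$ be real and $8$-tame. Then
\begin{align*}
\cL p_1&=(p_2-\tfrac12)p_1+p_3+O^*(\epsilon_1),\\
\cL p_2&=(p_2-1)p_2+2p_1p_3+3p_4+O^*(\epsilon_2),\\
\cL p_3&=(3p_2-\tfrac32)p_3+3p_1p_4+6p_5+\gamma p_2^3\ell^{-1/2}+O^*(\epsilon_3).
\end{align*}
For $j\le3$ we have $\cV p_j\le C_d\lambda^{2j+2}+O^*(\epsilon_j^2)$ and $\Delta p_j=O^*(\ell^{-1/2})$. If the same block is glued in two such matrices $S_\sigma,S_{\sigma'}$, then for $i,j\le3$
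\begin{equation}\label{eq:covp}
\tfrac\ell d\,\E\,\Delta p_i^\sigma\Delta p_j^{\sigma'}=2ij\,\ell^{-(i+j+2)/2}\tr S_\sigma^{i+1}S_{\sigma'}^{j+1}+O^*(\ell^{-1/2}).
\end{equation}
For complex $S$, we still have $\cL p_1=O(1)$, $\cV p_1=O(1)$ and $\Delta p_1=O^*(\ell^{-1/2})$.
\end{lemma}
\begin{proof}
Let $t_j=\tr S^j$ and $\Lambda=\|S\|$. From \eqref{eq:glue},
\[
\det(I-zS')\det(I-WS)=\det\bigl(I-zS-(W-z(I-\Pi))S\bigr).
\]
Factoring out $I-zS$ and passing to $d\times d$ determinants gives
\[
\frac{\det(I-zS')}{\det(I-zS)}=\det\Bigl(I-\sum_{a\ge1}z^aZ_a\Bigr),\qquad
Z_a=T[S^{a+1}]-(I+T[S])\Gamma[S^a].
\]
Taking logarithms,
\[
\Delta t_1=\tr Z_1,\qquad \Delta t_2=\tr(2Z_2+Z_1^2),\qquad \Delta t_3=\tr(3Z_3+3Z_1Z_2+Z_1^3).
\]

We have $\|[S^2]\|=O^*(1)$, $\E\|[S^2]\|^2=O^*(p_2)$, and $\|[S^j]\|\le\Lambda^{j-2}\|[S^2]\|$. An off-diagonal entry of $[S^2]$ has mean square $O(\lambda^4)$. Also,
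\[
Z_a=T[S^{a+1}]-[S^a]+O(\zeta\|[S^a]\|),\qquad Z_1=w_0[S^2]+O^*(\zeta).
\]
Expand $S^{a+1}$ in rank-one terms and apply Lemma~\ref{lem:mean}. This gives
\begin{align*}
\E\tr T[S^{a+1}]&=d\ell^{-2}(t_1t_{a+1}+t_{a+2})+O^*(\ell^{-2}\tr|S|^{a+1}),\\
\E\tr w_0[S^2]w_0[S^{a+1}]&=d\ell^{-2}(t_2t_{a+1}+t_{a+3})+O^*(\ell^{-2}\tr|S|^{a+1}).
\end{align*}
Moreover $\E\tr[S^a]=dt_a/\ell$.

Two further terms appear in $\Delta t_3$. In each we may replace $[S^2]$ by its diagonal, at a cost of $O^*(\lambda)$ in the mean. Then $\tr w_0[S^2]^2$ vanishes, and $\tr(w_0[S^2])^3$ has mean $d\gamma p_2^3+O^*(1/\ell)$. Collecting terms,
\begin{align*}
\E\Delta t_1&=d\ell^{-1/2}\bigl((p_2-1)p_1+p_3\bigr)+O^*(1/\ell),\\
\E\Delta t_2&=d\bigl((p_2-2)p_2+2p_1p_3+3p_4\bigr)+O^*(\epsilon_2),\\
\E\Delta t_3&=d\ell^{1/2}\bigl((3p_2-3)p_3+3p_1p_4+6p_5\bigr)+d\gamma p_2^3+O^*(\lambda+\ell^{-1/2}).
\end{align*}
The change of normalization from $\ell$ to $\ell-d$ adds $\frac j2p_j$ to $\cL p_j$. This proves the three formulas.

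Next, $\Delta t_j=j\tr w_0[S^{j+1}]+R_j$, where
\[
R_1=O^*(\zeta),\qquad R_2=O^*(\zeta\Lambda+\|[S^2]\|+\zeta^2),\qquad R_3=O^*(\zeta\Lambda^2+\Lambda+1).
\]
So $\ell^{1-j}\,\E R_j^2=O^*(\epsilon_j^2)$. The main term involves only off-diagonal entries, so its mean square is at most $C_d\|S^{j+1}\|_F^2/\ell^2$. The bounds on $\cV p_j$ and $\Delta p_j$ follow, and \eqref{eq:cov} gives \eqref{eq:covp}. The estimates for $t_1$ did not use that $S$ is real.
\end{proof}

We also need to follow the other quantities in the definition of tameness. Say that an increment has \emph{rates} $(a,b)$ if it is bounded above by a random variable $\delta$ with $|\delta|=O(\alpha)$, $\E\delta\le ad/\ell$ and $\E\delta^2\le bd/\ell$.

\begin{lemma}\label{lem:local}
Let $r,r'\in V_\ell$ have entries at most $8\alpha$ and squared norms at most $8X$. Put $g=[r]^TT[r']$, $x=\|r\|^2$ and $x'=\|\Pi(r+SET[r])\|^2$.
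\begin{enumerate}
\item The real and imaginary parts of $\pm g/\alpha$, and $\Delta D/Y^3$, have rates $(O(\alpha),O(\alpha))$.
\item With $z=x/X$, the increment $(x'-x)/X$ has rates
\[
\bigl((\chi-1+2|p_1|\lambda+3\lambda^2)z+O(\alpha),\ \ C_d\lambda^2z^2+O(\alpha)\bigr).
\]
\item $\Delta\chi$ has rates $(O(1),O(1))$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:mean} and \eqref{eq:T},
\[
|g|=O(\alpha^2),\quad \E g=O(Y\ell^{-3/2}),\quad \E|g|^2=O\bigl(\|r\|^2(\|r'\|^2+\alpha^2Y^3)\ell^{-2}\bigr).
\]
This handles $g$. Let $g_a$ be its value when $r=r'=Se_a$. On the unused stubs, the diagonal of $S$ changes by $(g_a)_a$ plus a centering correction of norm $O(\sqrt Y/\ell)$. The vector $(g_a)_a$ has norm $O(\alpha\sqrt Y)$, and its mean has norm $O(Y/\ell)$. As $\sum_a\|Se_a\|^2=O(\ell)$, its mean squared norm is $O(\alpha^2Y^3/\ell)$. Expanding the square gives the claim for $D$.

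For the second part, use $\Gamma\succeq I$ to get
\[
x'-x\le2\operatorname{Re}\,[S\bar r]^TT[r]+\|SET[r]\|^2-\|[r]+[S]T[r]\|^2 .
\]
We bound the three means in units of $dx/\ell$. The first is at most $2|p_1|\lambda+2\lambda^2+O^*(\ell^{-1/2})$ by Lemma~\ref{lem:mean}. The second is at most $\chi+\lambda^2+O^*(\ell^{-1/2})$, by \eqref{eq:T} and \eqref{eq:mean} with $A=S^*S$. The third is $-1+O(\alpha)$.

Each term is $O(\alpha X)$. The first has mean square at most $(C_d\lambda^2+O^*(1/\ell))x^2/\ell$. The second is at most a constant times
\[
\sum_{a\ne b}\|Se_{i_a}\|^2|r_{i_b}|^2+X\sum_a\zeta_a^2|r_{i_a}|^2 .
\]
Since $\E\|Se_{i_a}\|^4=O(X)$ and $\E|r_{i_b}|^4=O(\alpha^2X/\ell)$, its mean square is $O(\alpha^2X^2/\ell)$. So is that of the third.

Finally, $\Delta\|S\|_F^2\le2\operatorname{Re}\tr T[SS^*S]+\|SETE^TS\|_F^2$. The matrix $SS^*S$ has trace norm $O(\ell^{3/2})$, so the first term has mean $O(1)$ by Lemma~\ref{lem:mean}. It is $O^*(\sqrt\ell)$, and has mean square $O(\ell)$ by \eqref{eq:T}. The second term is $O^*(1)$, and is at most $C_d\sum_{a\ne b}\|Se_{i_a}\|^2\|Se_{i_b}\|^2+O^*(\zeta^2)$. So it has mean $O(1)$.
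\end{proof}

\section{One Pseudorandom Layer}\label{sec:layer}

Consider a layer that starts from real $1$-tame matrices $S_\pm\succeq-u$. Its duration $\Delta\tau$ is the sum of $d/\ell$ over its blocks, which is $(1+o(1))\alpha$. The total elapsed time is $\tau=\log(\ell_0/\ell)+o(1)$.

Call a state \emph{near} the starting state if both matrices are $2$-tame and $\succeq-u$, and each of $p_1,p_2,p_3$ has changed by at most $\alpha^{1/4}$. Let $W$ be the operator of the whole layer.

\begin{lemma}\label{lem:uniform}
Suppose the blocks of the layer are uniformly random, and glue them one at a time. With probability at least $1-\exp(-\log^{19}n)$, all intermediate states are near, and $\|(WS_\pm)^j\|=O(n2^{-j})$ for all $j$.
\end{lemma}
\begin{proof}
Fix a complex $t$ with $|t|\le2$, and start from the $4$-tame matrix $S=tS_\sigma$. Let $W_i$ and $\Pi_i$ belong to the first $i$ blocks, and let $\tilde S_i=S(I-W_iS)^{-1}$. The current matrix is $\Pi_i\tilde S_i\Pi_i$. We follow its values of $D/Y^3$, $\chi$ and $p_1$. We also follow $y^T\tilde S_iy'/\alpha$ and $\|\Pi_i\tilde S_iy\|^2/X$ for all original difference vectors, including those on stubs already used. Stop when one of these exceeds the bound required of an $8$-tame matrix.

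By \eqref{eq:wood}, the last two kinds of quantities change as in Lemma~\ref{lem:local}, with $r=\Pi_i\tilde S_iy$ and $r'=\Pi_i\tilde S_iy'$. So all increments have rates $(O(1),O(1))$. The total drift and variance are $O(\alpha)$, and the jumps are $O(\alpha)$. By Freedman's inequality \cite{Fre}, the chance that a given quantity grows by $\alpha^{1/4}/2$ is at most $\exp(-\Omega(\alpha^{-1/2}))$. We take a union bound over the polynomially many quantities.

For $t=1$ we also follow $\pm p_2$ and $\pm p_3$, using Lemma~\ref{lem:traces}. Lemma~\ref{lem:glue} preserves $S\succeq-u$ at each step. This proves the first claim.

For every $t$ in an $n^{-3}$-net of the disc, the final $\tilde S_i$ has entries $O(\alpha)$. Hence $(I-tWS_\sigma)^{-1}=I+W\tilde S_i$ has norm $O(n)$. As $\|WS_\sigma\|=O(\sqrt n)$, this bound extends to the whole disc. Cauchy's estimate gives the second claim.
\end{proof}

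We now transfer this to a pseudorandom layer. A \emph{test} is a real polynomial in the entries of the two matrices that is invariant under relabeling the stubs, has degree $O(\log n)$, and has coefficients of total absolute value $e^{O(\log^2n)}$. Its coefficients may depend on $\ell$ and on the starting state.

\begin{lemma}\label{lem:transfer}
There is an event, which we call \emph{success}, such that the following hold for a pseudorandom layer. It succeeds with probability at least $1-n^{-20}$. On success, $WS_\pm$ has spectral radius less than $1$, and $p_1,p_2,p_3$ change by at most $\alpha^{1/5}$. For every test $\Psi$,
\begin{equation}\label{eq:dynkin}
\E\bigl[1_{\rm success}\,(\Psi_{\rm end}-\Psi_{\rm start})\bigr]=\E\sum_i\frac d{\ell_i}\,\cL\Psi(\text{state }i)+O(n^{-20}).
\end{equation}
The sum on the right runs along a uniformly random layer, stopped at the first state that is not near.
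\end{lemma}
\begin{proof}
Relabel the stubs by the permutation of the layer. Then $W$ and $\Pi$ are fixed, and each entry of $S_\pm$ reads two values of the permutation. Let $j_0=\lceil\log^4n\rceil$, and put
\[
Z=\sum_{\pm}\sum_{j=0}^{j_0}2^j\|(WS_\pm)^j\|_F^2 .
\]
Always $Z\le e^{O(\log^5n)}$. For a uniform layer, $Z\le n^4$ on the event of Lemma~\ref{lem:uniform}. So with $R=\lceil\log^7n\rceil$ we have $\E(Z/n^5)^R\le2n^{-R}$. This is the mean of a polynomial of polylogarithmic degree, so it is at most $3n^{-R}$ for a pseudorandom layer. In both cases $\Pr[Z>n^5]\le3e^{-\log^8n}$.

When $Z\le n^5$, the Neumann series in \eqref{eq:glue} converges, its sum has norm $n^{O(1)}$, and truncating it after $j_0$ terms causes an error $n^{O(1)}2^{-j_0/2}$. Let $\Psi$ be any invariant polynomial of degree at most $\log^2n$ with coefficient sum at most $e^{\log^3n}$. Evaluate it at the truncated series. The result is always at most $e^{O(\log^7n)}$, and is within $e^{-\log^{3.5}n}$ of $\Psi_{\rm end}$ when $Z\le n^5$. It is also a polynomial of polylogarithmic degree in the relabeled entries. Therefore the two values of $\E[1_{Z\le n^5}\Psi_{\rm end}]$ differ by $O(e^{-\log^{3.5}n})$.

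Apply this to an even power of order $\frac14\log^2n$ of $(p_j-p_j^{\rm start})/\alpha^{1/5}$. By Lemma~\ref{lem:uniform} and Markov's inequality, $Z\le n^5$ and all changes are at most $\alpha^{1/5}$, except with probability $e^{-\Omega(\log^2n\log\log n)}$. This event is success. A test is at most $e^{O(\log^2n)}$ when $Z\le n^5$, so the exceptional events contribute $O(n^{-20})$. For the stopped uniform layer, \eqref{eq:dynkin} is a telescoping sum.
\end{proof}

In particular, suppose a nonnegative test satisfies $\cL\Psi\le a\Psi+b$ at all near states, with $|a|=O(\log n)$ and $b\ge0$. Applying \eqref{eq:dynkin} to $\Psi$ times a discount factor gives
\begin{equation}\label{eq:super}
\E[1_{\rm success}\Psi_{\rm end}]\le e^{a\Delta\tau}\Psi_{\rm start}+2b\Delta\tau+O(n^{-20}).
\end{equation}

Tameness can now be maintained for the whole of Step 3, as long as the traces behave. In a sum $\sum(\cdot)\Delta\tau$ over layers, the summand is evaluated at the start of each layer. Call the run \emph{controlled} so long as, for both signs,
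\begin{equation}\label{eq:control}
p_2\le2,\quad |p_1|\le K,\quad \sum\lambda^2\Delta\tau\le c_1,\quad \sum\bigl((p_2-1)_++\lambda\bigr)\Delta\tau\le K .
\end{equation}
Here $c_1>0$ is a small constant depending only on $d$.

\begin{lemma}\label{lem:persist}
Assume the conclusion of Theorem~\ref{thm:start}. With probability $1-o(1)$, every layer that starts while the run is controlled starts from $1$-tame matrices and succeeds.
\end{lemma}
\begin{proof}
Let $\theta=2\lceil50\log n\rceil$. Start with $X=\sqrt Y$. During a layer, multiply $X$ by $1+\nu d/\ell$ at each block, where
\[
\nu=\max_\pm\bigl((p_2-1)_++2K\lambda+C_d\theta\lambda^2\bigr)+\log^{-2}n
\]
is evaluated at the start of the layer and $C_d$ is large. If $c_1$ is small, \eqref{eq:control} keeps $X\le Y$.

Let $z$ range over $y^TS_\pm y'/\alpha$, $\|S_\pm y\|^2/X$ and $D_\pm/Y^3$, with $y,y'$ difference vectors on unused stubs. Consider the test $\Phi=\sum_z(3+z)^\theta$. At a near state $|z|\le2$. For an increment with rates $(a,b)$, Taylor's theorem gives
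\[
\cL(3+z)^\theta\le\theta(3+z)^{\theta-1}a+C_d\theta^2(3+z)^{\theta-2}b .
\]
Terms that belong to used stubs disappear, which only helps.

Now apply Lemma~\ref{lem:local}. The growth of $X$ adds $-\nu z$ to the first rate of $z=\|Sy\|^2/X$. This cancels all the terms that are not $O(\alpha)$; the summand $\log^{-2}n$ covers the difference between a near state and the starting state. So $\cL\Phi\le O(\theta^2\alpha)\Phi$.

Initially $z\le1/2$, so $\Phi\le n^5(3.5)^\theta$. If some $z$ exceeds $1$, then $\Phi\ge4^\theta$. By \eqref{eq:super} and the maximal inequality for nonnegative supermartingales, this has probability $o(1)$. There are only $\plog(n)$ layers, so failures also have probability $o(1)$.
\end{proof}

Step 4 is easier, because by then the matrices will be small.

\begin{lemma}\label{lem:last}
Let $S\succeq-u$ and $p_2\le\ell^{-0.55}$. A pseudorandom partition of all $\ell$ stubs is good for $S$ with probability $1-o(1)$.
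\end{lemma}
\begin{proof}
Expand $\|SWS\|_F^2=\tr WS^2WS^2$ over positions in the order of the stubs. There are $O(\ell)$ terms that involve two or three positions, and $O(\ell^2)$ that involve four. Every nonvanishing unrestricted sum in the averaging rule is at most $(\tr S^2)^2$. So the expectation is $O(p_2^2\ell)+o(1)=o(1)$. Hence $\|(SW)^2\|<1$ with probability $1-o(1)$, and Lemma~\ref{lem:glue} applies.
\end{proof}

\section{The main result}\label{sec:main}

The remaining ingredient is the following theorem, which we prove in Section~\ref{sec:edge}.

\begin{theorem}\label{thm:decay}
Assume the conclusion of Theorem~\ref{thm:start}. With probability at least a positive constant depending only on $d$, every layer of Step 3 succeeds, and at the end $p_2\le\ell^{-0.55}$ for both signs.
\end{theorem}

\begin{theorem}\label{thm:main}
For every $d\ge3$ there are a constant $c>0$ and a deterministic algorithm with the following properties. For every large $n$ and every seed of $\plog(n)$ bits, the algorithm defines a simple $d$-regular graph with between $n$ and $n+\plog(n)$ vertices. Given $n$, the seed and a vertex, it lists the neighbors of that vertex in time $\plog(n)$. For at least a $c$ fraction of the seeds, the graph is Ramanujan.
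\end{theorem}
\begin{proof}
Use the construction of Section~\ref{sec:construction}. The graphs $B$ and $H_1$ have polylogarithmic size. They can be sampled from the seed with statistical error $o(1)$, using rejection from the configuration model for $B$ and a fixed default graph if this fails. There are $\plog(n)$ pseudorandom permutations.

A neighbor inside $H$ is found by evaluating one permutation or its inverse. To find the block of a stub, follow its position through the layers until it is used. To find the stubs of a block, follow their positions backwards.

By Theorems~\ref{thm:start} and~\ref{thm:decay} and Lemma~\ref{lem:last}, with constant probability all layers succeed and the partition in Step 4 is good for both final matrices. Applying Lemma~\ref{lem:glue} to each layer, the whole partition is good for the original $S_+$ and $S_-$. Lemma~\ref{lem:criterion} finishes the proof.
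\end{proof}

\begin{corollary}
For every $d\ge3$ there are infinite families of $d$-regular Ramanujan graphs, and of bipartite ones, whose neighbor functions have Boolean circuits of size $\plog(n)$. The circuits can be found by a zero-error randomized algorithm in expected time $n^{O(1)}$, and by a deterministic algorithm in space $\plog(n)$.
\end{corollary}
\begin{proof}
Fix a good seed, and take the double cover for the bipartite case. Our proof gives strict inequalities. For a graph on $n'$ vertices these say that the integer matrix $4qn'I-n'A^2+d^2\one\one^T$ is positive definite. This can be tested through its leading minors, in polynomial time or in polylogarithmic space \cite{Ber}. Test random seeds, or test all of them.
\end{proof}

\section{Crossing the edge of the spectrum}\label{sec:edge}

The run begins with $p_1\approx0$, $p_2\approx1$ and $p_3$ tiny. In the equations of Lemma~\ref{lem:traces}, $p_2=1$ is an unstable equilibrium. The run stays close to it until $p_3$ has grown to a constant, which happens when $\ell\approx n^{2/3}$. At that point the noise has a constant chance of pushing $p_2$ below $1$, and then $p_2$ decays. We treat these three stages in turn.

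If the conclusion of Lemma~\ref{lem:persist} fails, we \emph{abort} the run and freeze all quantities. Each lemma below bounds the probability that the run either aborts or reaches the stated goal while remaining controlled. The constants are chosen in the order $\eta,\eta',\beta_0,K,h$.

\begin{lemma}\label{lem:stage1}
Let $\eta>0$ be small. With probability at least $0.9$, the run aborts or reaches a state with $\ell=n^{2/3+o(1)}$ in which, for both signs,
\[
|p_1|\le1/2,\qquad |p_2-1|\le\eta^{0.9},\qquad 0.85\eta\le p_3\le1.15\eta .
\]
\end{lemma}
\begin{proof}
Let $\omega=(\mu_0+\gamma)\ell_0\ell^{-3/2}$. It grows at rate $3/2$, and $\omega\ge\ell^{-1/2}/2$. In particular $O^*(\ell^{-1/2})\le2\omega^{0.98}$. Define
\[
z_1=\frac{p_1}{\omega^{0.6}},\qquad z_2=\frac{p_2-1}{\omega^{0.9}},\qquad z_3=\frac{p_3+\gamma\ell^{-1/2}}{\omega}-1,\qquad \Psi=\sum_\pm\sum_jz_j^2 .
\]
By Theorem~\ref{thm:start}, $\Psi=o(1)$ initially. Stop at the first layer that starts with $\omega\ge\eta$ or $\Psi>1/100$.

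At a state near an earlier starting state, $|p_1|+|p_2-1|+\lambda\le C_d\omega^{1/3}+\log^{-3}n$. By \eqref{eq:lambda}, we also have $\lambda^3\le C_d\omega(1+|z_3|)$. Lemma~\ref{lem:traces} now gives
\[
\cL z_1=(p_2-\tfrac75)z_1+\mathrm{err},\qquad \cL z_2=(p_2-\tfrac{27}{20})z_2+\mathrm{err},\qquad \cL z_3=\mathrm{err}.
\]
Each error is at most $\varrho(1+\sqrt\Psi)$, where $\varrho=C_d\omega^{1/20}+\log^{-2}n$. For $z_3$, this uses
\[
(\cL-\tfrac32)(p_3+\gamma\ell^{-1/2})=3(p_2-1)p_3+\gamma(p_2^3-1)\ell^{-1/2}+3p_1p_4+6p_5+O^*(\epsilon_3).
\]
The same lemma gives $\cV z_j\le\varrho(1+\Psi)$.

The coefficients of $z_1$ and $z_2$ above are negative, so $\cL\Psi\le C_d\varrho(1+\Psi)$. As $\omega$ grows geometrically, $\sum\varrho\Delta\tau\le C_d\eta^{1/20}+o(1)$. By \eqref{eq:super}, the stopped value of $\Psi$ has mean at most $C_d\eta^{1/20}+o(1)$. So with probability at least $0.9$ we stop because $\omega\ge\eta$, with $\Psi\le1/100$. Along the way $\sum\lambda^2\Delta\tau\le C_d\eta^{2/3}$ and the last sum in \eqref{eq:control} is at most $C_d\eta^{1/3}$. So the run is controlled.
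\end{proof}

Put $\delta=\eta^{2/3}/4$.

\begin{lemma}\label{lem:stage2}
Let $0<\eta'\le\eta/100$. There are constants $K_2\ge1$ and $c_2>0$ with the following property, provided $K\ge K_2$. Starting from the goal of Lemma~\ref{lem:stage1}, with probability at least $c_2$ the run aborts or, within time $1$, reaches a state in which for both signs
\[
p_2\le1-\delta,\qquad \lambda^3\le\eta',\qquad -K_2\le p_1\le1 .
\]
\end{lemma}
\begin{proof}
We change the measure for a short time $h$. Stop early if $p_2>2$, $p_3>2\eta$ or $|p_1|>K_2$ for some sign. In this proof $\Delta p_j$ is the change over a whole layer.

Let $F=\Delta p_2^++\Delta p_2^-$ and $\beta=\beta_0/h$. Reweight the seed of each layer by the density $1-\beta(F-\E F)$. This is $1+o(1)$, since $|F|\le2\alpha^{1/5}$. By \eqref{eq:dynkin}, the increments $\Delta p_j$ have means and second moments $O(\Delta\tau)$. So the total density has second moment at most $e^{O(\beta^2h)}$. By Cauchy--Schwarz, it suffices to prove the claim with probability $1/2$ under the new measure.

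The reweighting changes $\E\Delta p_j^\sigma$ by $-\beta\operatorname{Cov}(\Delta p_j^\sigma,F)$. Write $P_\sigma=|S_\sigma|/\sqrt\ell$. Since $S_\sigma\succeq-u$, replacing $S_\sigma/\sqrt\ell$ by $P_\sigma$ in \eqref{eq:covp} costs $o(1)$. Apply \eqref{eq:dynkin} to products of increments. We find that the covariance is $(b_j+o(1))\Delta\tau$, where $b_j$ is an average over near states of
\[
4j\tr\bigl(P_\sigma^{j+1}(P_+^3+P_-^3)\bigr).
\]
The matrix $P_+^3+P_-^3$ is positive semidefinite, and $\|P_\sigma\|\le\lambda\le1.3\eta^{1/3}$. Also $\lambda^{12}\le p_2^3p_6$ by H\"older's inequality. Therefore
\[
0\le b_j\le C_d,\qquad b_3\le2\eta^{1/3}b_2,\qquad b_2\ge\tfrac14(p_3)_+^4-o(1).
\]

Let $A_j=\beta\sum b_j\Delta\tau$, which is nondecreasing. Apart from the reweighting, the total drift and variance are $O(h)$. By Doob's inequality, with probability at least $1/2$ we have
\[
|p_j-p_j^{\rm start}+A_j|\le h^{1/3}
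\]
at all times, for all $j\le3$ and both signs, provided $h$ is small. As $A_1\le C_d\beta_0$, there is then no early stop if $K_2=1+C_d\beta_0$. Moreover $p_1\le1$.

Since $p_2\ge0$, we have $A_2\le2$. If $\beta_0$ is large in terms of $\eta'$, the lower bound on $b_2$ forces $p_3<\eta'/2$ at some time. As $A_3$ is nondecreasing, $\lambda^3\le\eta'$ at the end. It follows that $A_3\ge0.8\eta$, and so $A_2\ge0.4\eta^{2/3}$. Thus
\[
p_2\le1+\eta^{0.9}-0.4\eta^{2/3}+h^{1/3}\le1-\delta .
\]
This stage adds only $O(h)$ to the sums in \eqref{eq:control}.
\end{proof}

\begin{lemma}\label{lem:stage3}
Let $\eta'$ be small in terms of $\delta$, and let $K$ be large in terms of $\delta$ and $K_2$. Starting from the goal of Lemma~\ref{lem:stage2}, with probability at least $0.9$ the run aborts or ends Step 3 with $p_2\le\ell^{-0.55}$ for both signs.
\end{lemma}
\begin{proof}
Let $s$ be the time since the start of this stage. Put $a_1=200/\delta$, $a_2=200e^{6a_1}$ and $a_3=10e^{2a_1}$, and take $K\ge a_3K_2$. Stop when one of the following fails for some sign:
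\[
p_2\le\min\bigl(1-\tfrac\delta{200},\,a_1e^{-0.9s}\bigr),\qquad \lambda^3\le a_2\eta',\qquad -a_3K_2\le p_1\le a_3 .
\]
Until then $\sum p_2\Delta\tau\le2a_1$. Since $\lambda\le\min((a_2\eta')^{1/3},\sqrt{p_2})$, we can make $\sum\lambda\Delta\tau$ as small as we like by choosing $\eta'$ small. So the run is controlled. We show that each condition, for each sign, causes the stop with probability at most $0.01$.

\emph{The condition on $p_2$.} Let $f(p)=p+\dots+p^R$, with $R$ so large that $R(1-\delta/1000)^R\le0.01$. On $[0,1-\delta/1000]$ we have $f(p)\ge0.99p/(1-p)$ and
\[
f'(p)(p-1)p=-f(p)+Rp^{R+1}\le-0.99f(p).
\]
We use $-\ell^{-1/2}p_2\le p_3\le\lambda p_2$ and $O^*(\epsilon_2)\le o(1)p_2+\ell^{-0.9}$ in Lemma~\ref{lem:traces}. At near states this gives
\begin{align*}
\cL p_2&\le\bigl(p_2-1+3a_3\lambda+3\lambda^2+o(1)\bigr)p_2+\ell^{-0.9},\\
\cV p_2&\le\bigl(C_d\lambda^4+o(1)\bigr)p_2+\ell^{-0.9}.
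\end{align*}
So for small $\eta'$ we have $\cL f(p_2)\le-0.9f(p_2)+O(\ell^{-0.9})$.

The stage runs from $\ell=n^{2/3+o(1)}$ to $\ell\approx n^{2/5}$, so $\sum e^{0.9s}\ell^{-0.9}\Delta\tau=o(1)$. Initially $f(p_2)\le1/\delta$. By \eqref{eq:super} and the maximal inequality, $f(p_2)\le150\delta^{-1}e^{-0.9s}$ up to and including the stop, with probability at least $0.99$. This implies the condition.

\emph{The condition on $\lambda$.} The test $\Psi=p_3+2p_2\ell^{-1/2}$ is at least $\lambda^3$. For small $\eta'$ it satisfies $\cL\Psi\le(3p_2-1)\Psi+O^*(\ell^{-1/2})$. So $\Psi\exp(-3\sum p_2\Delta\tau)$ is a nonnegative supermartingale, up to errors of total size $o(1)$. With probability at least $0.99$ it stays below $200\eta'$.

\emph{The condition on $p_1$.} Write the change over a layer as $(p_2-\frac12)p_1\Delta\tau+\Delta U$. By \eqref{eq:dynkin} and Lemma~\ref{lem:traces}, the mean and second moment of $\Delta U$ are at most $(C_d\lambda^3+O(\alpha^{1/4}))\Delta\tau$ in absolute value. So for small $\eta'$ we have $\sup|U|\le1$ with probability at least $0.99$. The product of the factors $1+(p_2-\frac12)\Delta\tau$ over a time interval of length $s'$ is positive and at most $e^{2a_1-s'/2}$. Solving the linear recurrence for $p_1-U$ gives
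\[
|p_1-\vartheta p_1^{\rm start}|\le4e^{2a_1}\quad\text{for some }0<\vartheta\le e^{2a_1}.
\]
This implies the condition.

If the run is not stopped, then at the end $p_2\le a_1e^{-0.9s}=n^{-0.24+o(1)}$. This is less than $\ell^{-0.55}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Apply the three lemmas in turn. With probability at least $0.81c_2$, the run aborts or has the required properties. By Lemma~\ref{lem:persist}, it aborts with probability $o(1)$.
\end{proof}

\section{Conclusion}

The extreme eigenvalues of $G$ depend on walks of polynomial length, yet no step of our proof needs more than polylogarithmic independence. The reason is that the long walks are summed into the scattering matrix before the next layer is chosen. Each layer then has to pass only tests of low degree, and these tests may depend on all the earlier layers.

The main remaining problem is to remove the seed. We can recognize a good seed only by examining the whole graph. For the same reason, we cannot raise the success probability towards $1$ in polylogarithmic time. Progress on either problem seems to need a locally computable rule that produces the push of Lemma~\ref{lem:stage2}.

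\appendix

\section{Proof of Theorem~\ref{thm:start}}\label{sec:start}

We quote two results. The first follows from the rigidity and edge universality theorems of \cite{HMY}. We use that the limiting Tracy--Widom law gives mass more than $0.8$ to the negative axis, and take a union bound over the two edges.

\begin{theorem}[Huang, McKenzie and Yau]\label{thm:hmy}
There is a $c>0$ such that the following holds with probability at least $0.6$ for a uniformly random $d$-regular graph on $N$ vertices, with $N$ large. For both signs, the eigenvalues $x_1\le x_2\le\cdots$ of $2\sqrt q-\sigma A$ on $\one^\perp$ satisfy $x_1\ge cN^{-2/3}$, and $x_i\ge c(i/N)^{2/3}$ for $i\ge N^{1/10}$.
\end{theorem}

For the second, let $P$ be a self-adjoint matrix whose entries are noncommutative polynomials in unitaries and their inverses. Its \emph{complexity} is the largest of $2$, its size, its degree, the number of unitaries, and its norm in any unitary representation. Let $P_\infty$ be its value in the regular representation of the free group. Let $P_\pi$ be its value at permutation matrices of size $m$, and let $P_\pi^0$ be the restriction to vectors that sum to zero on each fibre. The following is a weak form of the effective strong convergence theorem of \cite{CGTV}.

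\begin{theorem}[Chen, Garza-Vargas, Tropp and van Handel]\label{thm:cgtv}
There is an absolute constant $C$ such that, for $P$ of complexity $L$, independent uniform permutations, and $0<\epsilon<1$,
\[
\Pr\bigl[\|P_\pi^0\|>\|P_\infty\|+\epsilon\bigr]\le(L/\epsilon)^C/m .
\]
\end{theorem}

We need a version for the pseudorandom lift in Step 2. Let $P^\circ$ be the constant term of $P$, after reducing all words.

\begin{lemma}\label{lem:lift}
Let $P$ have complexity $\plog(n)$, let $\epsilon\ge1/\plog(n)$, and let the permutations be pseudorandom. Then
\[
\E(\tr P_\pi-m\tr P^\circ)^2\le\plog(n),\qquad \E\sum_{a,i}\bigl((P_\pi)_{ai,ai}-P^\circ_{aa}\bigr)^2\le\plog(n),
\]
and $\|P_\pi^0\|\le\|P_\infty\|+\epsilon$ with probability at least $1-n^{-1/3}$.
\end{lemma}
\begin{proof}
For the two moments, it suffices to treat uniform permutations and a scalar polynomial of degree $L$, norm at most $2$, and constant term zero. We use the polynomial method of \cite{CGTV}. Let $x=1/m$, and let $\psi(x)$ be the first moment divided by $m^2$, or the second divided by $m$. Then $|\psi|\le4$.

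Expose the trajectories of two nontrivial reduced words from one or two fixed points. Each possible pattern is a labeled graph with $v$ vertices and $e\le2L$ edges. Every component contains a cycle, so $v\le e$. If $e_i$ edges have label $i$, the expected number of copies of the pattern is $(m)_v/\prod_i(m)_{e_i}$, where $(m)_v$ is the falling factorial.

Let $g(x)=\prod_{j<2L}(1-jx)^{2L}$. It follows that $\psi g$ agrees, for $m\ge2L$, with a polynomial of degree at most $10L^2$. This polynomial vanishes at zero, to second order in the first case. Let $x_0=1/(400L^4)$. Every point of $[0,x_0]$ is within $x_0^2$ of some $1/m\le x_0$. So Markov's inequality for polynomials bounds $\psi g$ by $8$ on this interval, and bounds its first two derivatives by $L^{O(1)}$. As $g\ge1/2$ there, both moment bounds follow.

For the norm, choose a polynomial $f$ of polylogarithmic degree with $0\le f\le2$ on the a priori range of the spectrum. We require $f(t)\le n^{-10}$ for $|t|\le\|P_\infty\|+\epsilon/2$, and $f(t)\ge1$ for $|t|\ge\|P_\infty\|+\epsilon$. A Bernstein polynomial will do. For uniform permutations, the first moment bound gives $\E(\tr f(P_\pi^0))^2\le\plog(n)$. By Theorem~\ref{thm:cgtv} and Cauchy--Schwarz, $\E\tr f(P^0_\pi)\le\plog(n)/\sqrt m$. This bound transfers to pseudorandom permutations, and Markov's inequality finishes the proof.
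\end{proof}

\paragraph{The base graph.}
Let $r=\lfloor\frac1{10}\log_qN\rfloor$. We claim that with probability at least $1/2$ the graph $B$ is connected, the ball of radius $r$ about $v$ is a tree, and on $\one^\perp$
\begin{equation}\label{eq:base}
2\sqrt q-\sigma A_B-u\,\Xi_v\Xi_v^T\succeq N^{-1}\qquad\text{for both signs}.
\end{equation}
Here $\Xi_v$ is the inclusion of the zero-sum vectors on the neighbors of $v$.

The ball is a tree with probability $1-o(1)$. Assume the conclusion of Theorem~\ref{thm:hmy}, and let $R=(2\sqrt q-\sigma A_B)^{-1}$ on $\one^\perp$. For a small constant $\epsilon$, let $R_\epsilon$ be $R$ with its eigenvalues capped at $1/\epsilon$. Then $R-R_\epsilon\succeq0$ has trace $O(\sqrt\epsilon N)+o(N)$.

By polynomial approximation, the entries of $R_\epsilon$ near $v$ converge to the corresponding entries on the infinite $d$-regular tree. There the uncapped Green's function is $u(1-u^2)^{-1}(\sigma u)^{\mathrm{dist}(x,y)}$. It acts as the scalar $u$ on the zero-sum vectors on the neighbors of a vertex. So for $99\%$ of the vertices $v$ we have $\Xi_v^TR\,\Xi_v\preceq u+O(\sqrt\epsilon)+o(1)$. As $u^2\le1/2$, the left side of \eqref{eq:base} is then at least $\frac14(2\sqrt q-\sigma A_B)$. This proves the claim, and we now fix such a $B$ and $v$.

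\paragraph{The universal cover.}
Let $\mathcal T$ be a component of the universal cover of $H_0$. It is an infinite tree, and distinct stubs in it are at distance at least $r$. Orient it towards an end, and let $(Of)(x)$ be the value of $f$ at the parent of $x$. With $D_0$ the indicator of the stubs,
\[
M_\infty:=2\sqrt q-\sigma A_{\mathcal T}-uD_0=u^{-1}(I-\sigma uO)^*(I-\sigma uO).
\]

The non-backtracking walk on $B$ is irreducible and doubly stochastic on $dN$ states. Its mean return times are $dN$, so its mean hitting times are at most $q(dN)^2$. Hence it avoids $v$ for $j$ steps with probability at most $2e^{-j/(C_dN^2)}$. Since $\|O^j\|^2$ is the largest number of descendants of a vertex at depth $j$,
\begin{equation}\label{eq:escape}
u^{2j}\|O^j\|^2\le2e^{-j/(C_dN^2)}.
\end{equation}
So $M_\infty\succeq N^{-4}/C_d$. Its inverse has kernel $u(1-u^2)^{-1}(\sigma u)^{\mathrm{dist}(x,y)}$, as one checks by substitution. The scattering matrix $S_\infty$ of $\mathcal T$ therefore has zero diagonal, and has entries $u(\sigma u)^{\mathrm{dist}(x,y)}$ elsewhere.

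The number $(S_\infty)_{xy}^2$ is the probability that the non-backtracking walk entering at $x$ leaves at $y$. So every diagonal entry of $S_\infty^2$ equals $1$. The diagonal entries of $S_\infty^3$ are nonnegative and independent of $\sigma$, because three distances between three points of a tree have even sum. Let $\mu_0$ be their average over the $d$ stubs of $H_0$.

\paragraph{The two lifts.}
Split $\cF$ into three parts: the functions constant on the fibres over $B$, the rest of the functions constant on the fibres over $H_1$, and the functions summing to zero on the fibres over $H_1$. The operator $M_\sigma$ preserves each part. On the first part it is the matrix in \eqref{eq:base}. On the other two it is the matrix polynomial $2\sqrt q-\sigma A-uD_0$, evaluated at the permutations of the corresponding lift. In the regular representation this polynomial is a sum of copies of operators $M_\infty$.

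Apply Theorem~\ref{thm:cgtv} and Lemma~\ref{lem:lift} to $3d$ minus this polynomial. With probability $1-o(1)$ we get $M_\sigma\succeq N^{-5}$, and so $\|S_\sigma\|\le N^5$.

Let $r'=\lceil10\log_qN\rceil$. With probability $1-o(1)$, every ball of radius $r'$ in $H_1$ contains at most one cycle. Indeed, exploring a ball exposes $O(q^{r'})$ edges, each of which closes a cycle with probability $O(q^{r'}/m_1)$. So the failure probability is $O(Nq^{4r'}/m_1)$. Fix such an $H_1$. Any two of its vertices are joined by at most $C_dq^{\max(j-r',0)}$ non-backtracking walks of length $j$.

For a stub $a$ of $H_1$, let $\Pi_a$ be the projection onto its fibre in the universal cover, and let $h_j=\max_au^j\|\Pi_aO^j\|$. Then $h_j^2\le C_dq^{-\min(j,r')}$. Together with \eqref{eq:escape}, this gives $\sum_jh_j\le C_d$ and $\sum_{j\ge r/2}h_j\le C_dq^{-r/4}$. The kernel of $S_\infty$ is dominated entrywise by $\sum_{j+j'\ge r}u^{j+j'}O^jO^{*j'}$. Hence, for all stubs $a,b$ of $H_1$,
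\begin{equation}\label{eq:blocks}
\|\Pi_aS_\infty\Pi_b\|\le C_dq^{-r/4}\le C_dN^{-1/40}=o(\alpha).
\end{equation}

\paragraph{The estimates.}
The polynomial $f(x)=x^{-1}\bigl(1-(1-x^2/9d^2)^{N^{11}}\bigr)$ is within $n^{-20}$ of $1/x$ on $[N^{-5},3d]$, and is at most $\plog(n)$ on $[-3d,3d]$. Replace $M_\sigma^{-1}$ by $f$ of the matrix polynomial over $H_1$ in the definition of $S_\sigma$. This gives a matrix polynomial $P$ of complexity $\plog(n)$.

Up to errors of norm $n^{-20}$, $P_\infty$ equals $S_\infty$, and $P_\pi^0$ equals the restriction of $S_\sigma$ to the vectors that sum to zero on the fibres over $H_1$. On the fibre-constant vectors, both $P_\pi$ and $S_\sigma$ have rank and norm at most $\plog(n)$. So that part contributes at most $\plog(n)/m$ to any entry, and at most $\plog(n)$ to the trace of any of the first three powers.

Apply the norm bound of Lemma~\ref{lem:lift} to $P_{ab}^*P_{ab}$ for all $a,b$. By \eqref{eq:blocks}, every entry of $S_\sigma$ is $o(\alpha)$ with probability $1-o(1)$. Apply the moment bounds to $P$, $P^2$ and $P^3$. Their constant terms have average diagonal entries $0$, $1$ and $\mu_0$, up to negligible errors, and every diagonal entry of $P^\circ$ is negligible. Markov's inequality gives the remaining estimates with probability $1-o(1)$. \qed

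\end{document}
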